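\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hdeg}{\operatorname{\widehat{deg}}}
\theoremstyle{definition}
\newtheorem{Defi}{Definition}[section]
\newtheorem{Question}[Defi]{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Defi]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}

\title{Globally nilpotent differential operators and trace fields of Picard--Fuchs equations}
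\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider symplectic local systems of arbitrary rank on a fixed curve which come from abelian schemes and have no unitary Galois conjugate. We show that the degree of the trace field is bounded by a polynomial in the degree of its maximal abelian subfield. The number of such local systems is bounded in the same way. The main step is a counting theorem for globally nilpotent differential operators of any order, which needs no bound on their field of definition.
\end{abstract}
\subjclass[2020]{Primary 14D07; Secondary 12H25, 11G50}
\maketitle

A differential equation which comes from geometry is globally nilpotent (\cite{Katz}), and a conjecture of Bombieri and Dwork predicts the converse. In order $2$, Dwork and Chudnovsky--Chudnovsky proposed short lists of such equations. Krammer (\cite{Kr}) and Bouw--M\"oller (\cite{BM}) showed that these lists are incomplete. The examples of \cite{BM} are direct factors of Picard--Fuchs equations of families of curves with real multiplication. One is therefore led to ask how many such equations exist on a given curve, and which fields of real multiplication occur.

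Let $U$ be a smooth curve over a number field. The \emph{trace field} $E$ of a local system on $U$ is the field generated by the traces of its monodromy. Deligne (\cite{De}) showed that only finitely many local systems of given rank come from geometry if $[E:\QQ]$ is bounded. Litt (\cite{Li}) showed that it suffices that $E$ embeds into a fixed $p$-adic field. Lam (\cite{La}) needs no condition on $E$ in rank $2$, if $U$ is proper of genus $2$, or if $U$ is a line with four punctures and the local monodromy is unipotent. In general some condition is needed, even for fixed local monodromy: Lam and Litt (\cite{LL}) found infinite families. In their examples, as for hypergeometric equations, $E$ is abelian over $\QQ$.

We show that the growth of the abelian part of $E$ is the only source of infinite families, for symplectic equations of every rank. Let $\cV_n(U)$ be the set of isomorphism classes of complex local systems $V$ on $U$ such that
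\begin{itemize}
\item[(i)] the monodromy group of $V$ is Zariski dense in $\Sp_{2n}(\CC)$,
\item[(ii)] $V$ is a direct factor of $R^1f_*\CC$ for an abelian scheme $f$ over $U$,
\item[(iii)] no Galois conjugate of $V$ is unitary.
\end{itemize}
Condition (iii) holds as soon as one local monodromy of $V$ has infinite order. We write $E^\ab$ for the largest subfield of $E$ which is abelian over $\QQ$.

\bigskip\noindent{\bf Theorem \ref{mainthm}.} {\em There is a constant $C=C(U,n)$ such that, for every $m\geq 2$, at most $m^C$ local systems in $\cV_n(U)$ satisfy $[E^\ab:\QQ]\leq m$. In particular, every $V\in\cV_n(U)$ satisfies
\[ [E:\QQ]\leq \bigl(2\,[E^\ab:\QQ]\bigr)^C. \]}

For example, only finitely many $V\in\cV_n(U)$ have $E^\ab=\QQ$, although $[E:\QQ]$ is not bounded in advance. The theorem also bounds the number of $V$ with $[E:\QQ]\leq m$ by a polynomial in $m$. Polynomial growth does occur, for every $n$ (Remark \ref{sharprem}).

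The proof rests on a result on differential operators which does not assume that they come from geometry. Let $h(L)$ be the height of an operator $L$ over $\Qbar$. Let $\beta(L)$ be the sum of $(\log p)/p$ over the places at which $L$ is not nilpotent, weighted by local degrees. It is finite if $L$ is globally nilpotent. We refer to \S~\ref{gensec} for the definitions.

\bigskip\noindent{\bf Theorem \ref{countthm}.} {\em Consider operators over $\Qbar$ of fixed order and degree whose singularities in $U$ are apparent, with bounded exponents. Those with $h(L)+\beta(L)\leq T$, where $T\geq1$, have at most $e^{CT}$ different monodromy characters.}

\bigskip
This is a Northcott property without a bound on the degree of the field of definition. It is proved in \S~\ref{countsec} with the determinant method of Bombieri--Pila and Heath-Brown (\cite{BP}, \cite{HB}). The $p$-curvature confines our operators to a hypersurface of degree $O(p)$ modulo $p$, and we exploit that $\sum(\log p)/p$ diverges. This divergence is also behind the algebraicity theorems of Chudnovsky--Chudnovsky, Andr\'e and Bost (see \cite{Bo}).

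To deduce Theorem \ref{mainthm}, we attach an operator to each Galois conjugate of $V$. Its denominators are governed by finite inertia groups, whose characters take values in $E^\ab$ (\S~\ref{redsec}). Its apparent singularities are controlled on average by Bost's lower bound for the Faltings height (\S~\ref{heightsec}). This bound is the reason for conditions (ii) and (iii). We do not treat local systems of higher weight, and we prove no case of the Bombieri--Dwork conjecture.

\section{Generalities on differential equations}\label{gensec}

Let $X$ be a smooth, projective, geometrically connected curve over a number field $k\subset\Qbar\subset\CC$, and let $U=X\smallsetminus S$ with $S$ finite. We fix a nonconstant $t\in k(X)$ and put $\partial=\partial/\partial t$. The letter $C$ denotes positive constants which depend only on the fixed data. Its value may change from line to line.

For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\QQ$, and $w_v=[K_v:\QQ_v]/[K:\QQ]$. If $v$ is finite, $p$ denotes its residue characteristic. A \emph{Gauss valuation} above $v$ is an absolute value on $K(X)$ which extends the Gauss norm of $K(t)$. We use the same term for $\Qbar(X)$.

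Fix $r\geq2$ and a finite-dimensional subspace $\Gamma\subset k(X)$ with a basis. We regard an operator
\[ L=a_0\partial^r+a_1\partial^{r-1}+\dots+a_r,\qquad a_i\in\Gamma\otimes\Qbar,\quad a_0\neq0, \]
as a point of $\PP=\PP(\Gamma^{r+1})\simeq\PP^M$ outside the linear subspace $\Pi=\{a_0=0\}$. We write $\|L\|_v$ for the maximum of the absolute values of its coordinates, and $h(L)$ for its logarithmic Weil height.

Let $\nabla$ be the action of $\partial$ on the differential module defined by $L$. In the basis $1,\partial,\dots,\partial^{r-1}$ we have
\begin{equation}\label{Geq}
\nabla^j=\sum_i\binom ji G_{j-i}\,\partial^i,\qquad G_0=1,\quad G_{j+1}=\partial G_j+G_1G_j,
\end{equation}
where $G_1$ is the companion matrix. Over a nonarchimedean valued field, the \emph{spectral radius} $|\nabla|_{\rm sp}=\lim\|\nabla^j\|^{1/j}$ does not depend on the basis.

\begin{Defi}\label{nildef}
The operator $L$ is \emph{nilpotent at} a finite place $v$ of $\Qbar$ if $|\nabla|_{\rm sp}\leq|p|^{1/(rp)}$ for every Gauss valuation of $\Qbar(X)$ above $v$. This only depends on the restriction of $v$ to a field of definition $K\supset k$ of $L$. We put
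\[ \beta(L)=\sum_{v}w_v\frac{\log p}{p}, \]
where $v$ runs over the finite places of $K$ at which $L$ is not nilpotent. We let $\Sigma(T)$ be the set of operators with $h(L)+\beta(L)\leq T$.
\end{Defi}

If $L$ is globally nilpotent in the sense of \cite{Katz}, then $\nabla^{rp}\equiv0\pmod p$ for almost all $p$. Hence $\beta(L)$ is finite.

We also fix integers $b,B\geq1$. We call $L$ \emph{apparent on $U$} if at each point of $U$, with local parameter $z$, it has a basis of solutions $z^{\alpha_i}f_i$ of the following form. The $f_i$ are holomorphic units, and the $\alpha_i\in\frac1b\ZZ\cap[-B,B]$ are congruent modulo $\ZZ$. These operators form a constructible set $\cC\subset\PP\smallsetminus\Pi$, since the condition at a point involves only a bounded jet of $L$. The local monodromy of $L\in\cC$ at a point of $U$ is a scalar $b$th root of unity. Therefore
\[ \chi_L(\gamma)=(\text{trace of the monodromy along }\gamma)^b \]
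is a well-defined function on $\pi_1(U)$. We call it the \emph{monodromy character}. For $b=1$ it determines the semisimplified monodromy representation.

The following lemma is in the spirit of Christol and Dwork (compare \cite{Ke}, Chapter 6).

\begin{Lemma}\label{speclem}
Let $L$ be an operator of order $r$ over a nonarchimedean valued field, of any characteristic, on which $\partial$ has norm at most $1$.
\begin{itemize}
\item[(a)] If $|a_i|>|a_0|$ for some $i$, then $|\nabla|_{\rm sp}>1$.
\item[(b)] Suppose that $0<|p|<1$, that $\|\partial^p\|\leq|p|$, and that $|\nabla|_{\rm sp}\leq|p|^{1/(rp)}$. Then all eigenvalues of $G_p$ have absolute value at most $|p|^{1/r}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $G$ be a linear map, let $\nu$ be the largest absolute value of its eigenvalues, and let $Z$ be an additive map. Suppose that $\|G\|\leq\nu$ and $\|Z\|<\nu$ for some norm. Then $\|G^j\|=\nu^j$ and $\|(G+Z)^j-G^j\|<\nu^j$. Hence $G+Z$ has spectral radius $\nu$.

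For (a), we apply this to $G=G_1$ and $Z=\partial$. Here $\nu=\max|a_i/a_0|^{1/i}>1$, and we use the norm which gives the basis vector $\partial^i$ length $\nu^i$.

In (b), part (a) implies that $\|G_j\|\leq1$ for all $j$. By (\ref{Geq}) we have $\nabla^p=G_p+Z$ with $\|Z\|\leq|p|$. Suppose that $\nu>|p|^{1/r}$ for $G=G_p$, and put $\|x\|'=\max_{0\leq i<r}\nu^{-i}\|G_p^ix\|$. Then $\|G_p\|'\leq\nu$ by Cayley--Hamilton, and $\|x\|\leq\|x\|'\leq\nu^{1-r}\|x\|$. Therefore $\|Z\|'\leq|p|\nu^{1-r}<\nu$. We find $|\nabla|_{\rm sp}^p=\nu>|p|^{1/r}$, which is a contradiction.
\end{proof}

\begin{Lemma}\label{formlem}
There is an integer $N_0\geq1$ with the following property. Let $v$ be a finite place of $\Qbar$ with $p\nmid N_0$. Let $W$ be an irreducible subvariety of the reduction of $\PP$ at $v$ which meets $\Pi$, but is not contained in $\Pi$. Then there is a $v$-integral form $P$ of degree $rp$ over $k$ which does not vanish identically on $W$, such that
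\[ |P(L)|_v\leq|p|_v^{1/r}\,\|L\|_v^{rp}\qquad\text{for all $L$ which are nilpotent at $v$.} \]
\end{Lemma}

\begin{proof}
Choose a smooth $\cO_k[1/N_0]$-algebra $\mathcal A$ with fraction field $k(X)$ which has geometrically integral fibers and is \'etale over the $t$-line. We may assume that $\mathcal A$ contains the basis of $\Gamma$, and that this basis is linearly independent in every fiber. The fiber at $v$ defines a Gauss valuation $\xi$. The operators $\partial^j/j!$ preserve $\mathcal A$, so $\|\partial\|\leq1$ and $\|\partial^p\|\leq|p|$.

By (\ref{Geq}), the entries of $a_0^jG_j$ are forms of degree $j$ on $\PP$ with coefficients in $\mathcal A$. Let $c_1,\dots,c_r$ be the nonleading coefficients of the characteristic polynomial of $G_p$. Then $a_0^{rp}c_j$ is a form of degree $rp$. We expand it in terms of finitely many elements of $\mathcal A$, localized at $v$, which are linearly independent modulo $v$. The coefficients are $v$-integral forms $P$ over $k$. They satisfy the required inequality, by Lemma \ref{speclem}.(b) and since $|a_0|_\xi\leq\|L\|_v$.

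Suppose that all these forms vanish on $W$. The generic point of $W$ is then an operator in characteristic $p$ for which $\nabla^p=G_p$ is nilpotent. Choose a discrete valuation of the function field of $W$ with center in $W\cap\Pi$. Extend it to the function field of the product of $W$ with the fiber of $\mathcal A$. For this valuation, $\|\partial\|\leq1$ and $|a_0|<\max|a_i|$. This contradicts Lemma \ref{speclem}.(a).
\end{proof}

\section{Counting globally nilpotent operators}\label{countsec}

The height of a subvariety of $\PP$ is the height of its Chow form. We use three known results.

\smallskip
(1) For polynomials of degree $\delta\geq2$ in a fixed number of variables, there are \emph{Noether forms} in the coefficients. They have integer coefficients, and their degree and logarithmic size are at most $\delta^C$. Over any field, they all vanish at a polynomial if and only if it is not absolutely irreducible of degree $\delta$ (\cite{Ka}, Theorem 7).

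(2) The Hilbert function of an integral projective variety $Y$ of dimension $y$ and degree $\delta$ over an algebraically closed field satisfies
\begin{equation}\label{Hilbeq}
\delta\binom{D-\delta+y}{y}\leq H_Y(D)\leq\delta\binom{D+y}{y}\qquad(D\geq\delta).
\end{equation}
The upper bound is due to Chardin (\cite{Ch}). The lower bound follows by projecting $Y$ birationally onto a hypersurface.

(3) If a form $F$ does not vanish on $Y$, the heights of the components of $Y\cap\{F=0\}$ are bounded by a polynomial in the degrees and heights of $Y$ and $F$. This is the arithmetic B\'ezout theorem (\cite{BGS}).

\begin{Prop}\label{detprop}
Let $T\geq1$. Let $Y\subset\PP$ be a geometrically irreducible subvariety over a number field $K\supset k$ which meets $\Pi$, but is not contained in $\Pi$. Suppose that $e^T$, $[K:\QQ]$, and the degree and height of $Y$ are at most $\Delta$. Then there is a form over $K$, of degree and height at most $\Delta^C$, which vanishes on $Y\cap\Sigma(T)$ but not on $Y$.
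\end{Prop}

\begin{proof}
Let $y$ and $\delta$ be the dimension and degree of $Y$. Normalize the Chow form so that one coefficient is $1$, and choose a nonzero value $\Phi$ of a Noether form at it. We call a finite place $v$ \emph{good} if $p\nmid N_0$, and if $\Phi$ and all nonzero coefficients of the Chow form are units at $v$.

At a good place the reduced Chow form is absolutely irreducible. Hence the reduction $Y_v$ of $Y$ is geometrically integral of degree $\delta$. It meets $\Pi$. Choose a coordinate which vanishes on $\Pi$ but not on $Y$. The Chow form remains nonzero modulo $v$ when this coordinate is substituted as one of its arguments. Therefore $Y_v\not\subset\Pi$.

For $\alpha\in K^\times$, the sum of $w_v\log p$ over the finite places with $|\alpha|_v\neq1$ is at most $2[K:\QQ]h(\alpha)$. Hence the sum of $w_v\log p$ over the places which are not good is at most $\Delta^C$. Splitting at $p=\Delta^C$, we see that the sum of $w_v(\log p)/p$ over these places is at most $C\log\Delta$. By Mertens' theorem, every integer $Q\geq\Delta$ therefore satisfies
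\begin{equation}\label{Mertenseq}
\sum_{v\text{ good},\ p\leq Q}w_v\frac{\log p}{p}\geq\log Q-C\log\Delta.
\end{equation}

Put $D=4MrQ$ and $R=H_Y(D)$. Choose monomials $f_1,\dots,f_R$ which form a basis of the forms of degree $D$ on $Y$. Let $L_1,\dots,L_R\in Y\cap\Sigma(T)$. We estimate $\Theta=\det(f_i(L_j))$ at the places of a number field over which the $L_j$ are defined. At every finite place, $|\Theta|_v\leq\prod_j\|L_j\|_v^D$. At an infinite place, the same holds with an extra factor $R!$.

Now let $v$ be good, with $p\leq Q$. Let $P$ be the form which Lemma \ref{formlem} attaches to $Y_v$. Put
\[ k_p=\lfloor Q/p\rfloor\geq Q/(2p),\qquad D'=D-rpk_p. \]
Then $D'-\delta\geq(1-\frac1{2M})D$, so (\ref{Hilbeq}) gives $H_{Y_v}(D')\geq(1-\frac1{2M})^MR\geq R/2$. The restrictions to $Y$ of the $v$-integral forms of degree $D$ form a free module of rank $R$. Since $Y_v$ is integral and $P$ does not vanish on it, this module has a basis in which at least $R/2$ elements are $v$-integral multiples of $P^{k_p}$. The $f_i$ are integral combinations of this basis. Let $n_v$ be the number of $j$ such that $L_j$ is not nilpotent at $v$. Expanding the determinant in the new basis yields
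\[ |\Theta|_v\leq|p|_v^{\,k_p(R/2-n_v)/r}\prod_j\|L_j\|_v^D. \]

Suppose that $\Theta\neq0$. We apply the product formula and divide by $R$. This gives
\[ \frac{Q}{4r}\sum_{v\text{ good},\ p\leq Q}w_v\frac{\log p}{p}\ \leq\ \log R+DT+\frac{Q}{rR}\sum_j\beta(L_j)\ \leq\ CQT. \]
Since $T\leq\log\Delta$, this contradicts (\ref{Mertenseq}) for $Q=\lceil\Delta^{C_0}\rceil$ with a large constant $C_0$.

For this $Q$, the matrix $(f_i(L))$ with $L$ running over $Y\cap\Sigma(T)$ thus has rank less than $R$. Choose a linear relation between the $f_i$ on $Y\cap\Sigma(T)$ with minimal support. It is determined by its support up to a scalar. Since $Y\cap\Sigma(T)$ is stable under $\mathrm{Gal}(\Qbar/K)$, we may take it over $K$. By Cramer's rule its height is at most $R(DT+\log R)\leq\Delta^C$.
\end{proof}

\begin{Lemma}\label{completelem}
Let $Y\subset\PP$ be an irreducible subvariety whose generic point lies in $\cC$. If $Y\cap\Pi=\emptyset$, then $\chi_L$ is the same for all $L\in Y\cap\cC$.
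\end{Lemma}

\begin{proof}
Let $\gamma\in\pi_1(U)$ and $L_0\in Y(\CC)$. Since $L_0\notin\Pi$, we may represent the conjugacy class of $\gamma$ by a loop which avoids the zeros of the leading coefficient of $L_0$, the poles of $\Gamma$, and the zeros and poles of $dt$. The $b$th power of the trace along this loop is holomorphic near $L_0$, and it equals $\chi_L(\gamma)$ for $L\in\cC$. These local functions agree on a dense set. They therefore define a holomorphic function on the compact connected space $Y(\CC)$, which is constant.
\end{proof}

\begin{Thm}\label{countthm}
There is a constant $C$ such that the following holds for all $T\geq1$.
\begin{itemize}
\item[(a)] The operators in $\cC\cap\Sigma(T)$ have at most $e^{CT}$ different monodromy characters.
\item[(b)] Fix a nonzero $a_0\in\Gamma$, on which $C$ may depend. Then $\Sigma(T)$ contains at most $e^{CT}$ operators with leading coefficient $a_0$. Each is defined over a field of degree at most $e^{CT}$.
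\end{itemize}
\end{Thm}

\begin{proof}
Write $\cC$ as a finite union of sets $Z\smallsetminus Z'$, with $Z$ irreducible and $Z'\subset Z$ closed. We treat each of them as follows, starting with $Y=Z$. If $Y\subset Z'$, we discard $Y$. Otherwise the generic point of $Y$ lies in $\cC$. If $Y\cap\Pi=\emptyset$, then $Y$ contributes a single character, by Lemma \ref{completelem}. In the remaining case, we replace $Y$ by the components of its intersection with the hypersurface of Proposition \ref{detprop}.

Each step lowers the dimension. By B\'ezout's theorem and (3), it produces at most $\Delta^C$ components, and their degrees, heights and degrees of fields of definition are at most $\Delta^C$. We start with $\Delta\leq e^{CT}$, and there are at most $M$ steps. This proves (a).

For (b), we start with the linear subspace of $\PP$ on which the leading coefficient is a multiple of $a_0$, and let $Z'$ be its intersection with $\Pi$. This is a hyperplane, so it meets every subvariety of positive dimension. The procedure therefore ends with at most $e^{CT}$ points. The set we have counted is stable under $\mathrm{Gal}(\Qbar/k)$, which gives the last statement.
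\end{proof}

Part (b) applies to the Ap\'ery-like equations of \cite{Za}, with fixed singular points. It shows that an accessory parameter $\lambda\in\Qbar$ has degree at most $e^{C(1+h(\lambda)+\beta(L))}$.

\section{Reduction of Picard--Fuchs equations to characteristic $p>0$}\label{redsec}

From now on we fix $n\geq1$, and put
\[ r=\binom{2n}{n}-\binom{2n}{n-2}\geq n+1. \]
We choose $t$ such that it has a pole at each point of $S$, and is \'etale over the disc $|t|\leq3$ for every complex embedding of $k$. To achieve this, take any nonconstant function with poles at $S$, subtract a rational number which is not a critical value, and multiply by a large integer. Constants now depend only on $U$, $n$ and $t$.

Let $V\in\cV_n(U)$. Let $E$ be its trace field, and put $d=[E:\QQ]$. Choose $m\geq2$ with $[E^\ab:\QQ]\leq m$. The Galois conjugates $V_\sigma$ of $V$ are indexed by the $d$ embeddings $\sigma$ of $E$, and are pairwise nonisomorphic.

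\begin{Lemma}\label{abelianlem}
There are a number field $K\supset k$, an integer $\mu\geq1$, and a principally polarized abelian scheme $f:A\to U_K$ with $R^1f_*\CC\simeq\bigoplus_\sigma V_\sigma^{\oplus\mu}$, such that
\[ \mathrm{End}(A)\otimes\QQ=\mathrm{End}(R^1f_*\QQ). \]
The center of this algebra is $E$. The Hodge numbers of each $V_\sigma$ are $(n,n)$.
\end{Lemma}

\begin{proof}
Let $W$ be the simple $\QQ$-local system such that $W_\CC$ contains $V$. By (ii), it contains a lattice, and each $V_\sigma$ underlies a polarized complex variation of Hodge structure with at most two Hodge types. This variation is unique up to renumbering (\cite{De}, Proposition 1.13). Both types occur, by (iii).

By uniqueness, the symplectic form $\psi$ pairs the two types with each other. Write the hermitian polarization as $i\psi(x,Jy)$ with $J$ antilinear. Then $J$ exchanges the two types, on which the hermitian form has opposite signs. This implies that the scalar $J^2$ is positive. Hence $V_\sigma$ is the complexification of a real variation of weight one.

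We obtain a variation of weight one on $W_\RR$ for which all endomorphisms and all flat alternating forms are Hodge classes. The polarizations form a nonempty open set of such forms, so there is a rational one. By Borel's extension theorem, $W$ comes from a polarized abelian scheme over $U_\CC$. Spreading out and specializing does not change the local system, so we may assume that the abelian scheme and its endomorphisms are defined over a number field. Zarhin's trick, which replaces $W$ by $W^{\oplus8}$, provides a principal polarization.
\end{proof}

We enlarge $K$ whenever it is convenient. Let $g=n\mu d$ be the relative dimension of $A$. Let $H$ be its first de Rham cohomology, $\omega\subset H$ the Hodge bundle, and $\nabla$ the Gau\ss--Manin derivative in the direction $\partial$. If $K$ splits the endomorphism algebra, we have a decomposition of filtered connections
\begin{equation}\label{decompeq}
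(H,\omega)=\bigoplus_{i=1}^{\mu d}(H_i,\omega_i),
\end{equation}
in which each $V_\sigma$ occurs $\mu$ times.

Let $\xi$ be a Gauss valuation of $K(X)$. Let $F_0\subset F$ be the strict henselizations of $K(t)$ and $K(X)$ at $\xi$. By Grothendieck (\cite{SGA}, \S\S~3--4), there is a smallest extension $F_1/F$ over which $A$ has semistable reduction. It is Galois, and its group $G$ acts faithfully on the semisimplification of the Tate module $V_\ell(A)$ for $\ell\neq p$.

\begin{Lemma}\label{inertialem}
There is an integer $N\leq m^C$, depending only on $E^\ab$ and the fixed data, which is divisible by $r\,(\deg t)!\,|G|$ for all $K$ and $\xi$.
\end{Lemma}

\begin{proof}
The Galois action commutes with the endomorphisms of $A$. Hence $V_\ell(A)\otimes\Qbar_\ell=\bigoplus_\sigma W_\sigma^{\oplus\mu}$ with $\dim W_\sigma=2n$. An element $\gamma\in G$ acts on the semiabelian special fibers of $A$ and its dual. For $a\in E$, the trace of $\gamma a$ on the semisimplification of $V_\ell(A)$ is therefore a sum of traces of rational endomorphisms of tori and abelian varieties, as in \cite{SGA}, Th\'eor\`eme 4.3. So
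\[ \mu\sum_\sigma\sigma(a)\tr(\gamma\mid W_\sigma^{\rm ss})\in\QQ\qquad\text{for all }a\in E. \]
It follows that $\tr(\gamma\mid W_\sigma^{\rm ss})=\sigma(c_\gamma)$ for some $c_\gamma\in E$. In particular, $G$ acts faithfully on each $W_\sigma^{\rm ss}$. Since $c_\gamma$ is a sum of roots of unity, it lies in $E^\ab$.

If $\gamma$ has prime power order $q$, then a primitive $q$th root of unity is an eigenvalue of $\gamma$. Hence $[E^\ab(\zeta_q):E^\ab]\leq2n$. Let $N_1$ be the least common multiple of all prime powers $q$ which satisfy this inequality. For such a $q\geq16n^2$, the field $E^\ab\cap\QQ(\zeta_q)$ has degree at least $q/(4n)\geq\sqrt q$. For powers of different primes these fields are linearly disjoint. We conclude that $N_1\leq Cm^2$.

By Jordan's theorem, $G$ has an abelian subgroup of index at most $J=J(n)$. The order of this subgroup divides $N_1^{2n}$. We take $N=r\,(\deg t)!\,J!\,N_1^{2n}$.
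\end{proof}

We assume that $K$ contains the $N$th roots of unity. Put $\overline F_0=F_0\Qbar$. The field $F_0$ has a constant uniformizer, so $\overline F_0$ contains every tame extension of $F_0$.

\begin{Prop}\label{latticeprop}
There is a finite extension $F'/F_1$ and a self-dual lattice $\Lambda\subset H\otimes F'$, whose intersection with $\omega\otimes F'$ consists of the invariant differentials of the semistable model, such that:
\begin{itemize}
\item[(a)] the norm of $\nabla$ with respect to $\Lambda$ is at most $|N|_\xi^{-2}$;
\item[(b)] if $p\nmid N$, then $F'\subset\overline F_0$, and $\nabla^p$ acts on $\Lambda\otimes\cO_{\overline F_0}/p$ as a linear map of square zero.
\end{itemize}
\end{Prop}

\begin{proof}
On $F_0$, the derivation $\partial$ has norm at most $1$. We claim that in a cyclic extension of henselian fields of prime degree $q$, where the base contains the $q$th roots of unity, this norm grows at most by a factor $|q|^{-2}$. Indeed, an element $z$ of the extension is a sum of eigenvectors $z_j$ of the Galois group, with $|z_j|\leq|q|^{-1}|z|$. Moreover, $z_j^q$ lies in the base, and $\partial z_j/z_j=q^{-1}\partial(z_j^q)/z_j^q$.

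Choose a prime $\ell\geq3$ different from $p$. Let $F'$ be generated by $F_1$, the Galois closure of $F/F_0$, and the $\ell$-torsion of $A$. The last step has degree a power of $\ell$, since the reduction is already semistable. Galois groups over strictly henselian fields are solvable. So $F'/F_0$ is a tower of cyclic extensions of prime degree, and the product of these degrees divides $N$ times a power of $\ell$. Hence $\partial$ has norm at most $|N|^{-2}$ on $F'$. If $p\nmid N$, the extension is tame.

The abelian variety defines an $\cO_{F'}$-point of a smooth toroidal compactification of the moduli space with level $\ell$. On this compactification, de Rham cohomology extends to a self-dual vector bundle with a logarithmic connection, and it contains the Hodge bundle of the semiabelian scheme as a subbundle (\cite{FC}, IV.6 and VI.4). Let $\Lambda$ be its pullback. In local coordinates $z_j$, the matrix of $\nabla$ is an integral combination of the $\partial z_j$ and of the $\partial z_j/z_j$ for the boundary coordinates. This proves (a).

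By Katz (\cite{Katz}, \S~5), the $p$-curvature of the first de Rham cohomology vanishes on both graded pieces of the conjugate filtration. So the product of any two of its values is zero. By density, this also holds along the boundary. If $p\nmid N$, each boundary coordinate pulls back to a constant times a unit, and the $p$-curvature commutes with this pullback. Since $\partial^p\equiv0\pmod p$ on $\cO_{\overline F_0}$, the $p$-curvature in the direction $\partial$ is $\nabla^p$. This proves (b).
\end{proof}

\section{The height of the Picard--Fuchs equation}\label{heightsec}

We first attach an operator of order $r$ to each summand in (\ref{decompeq}). Let $\cM_i\subset\bigwedge^nH_i$ be the primitive part for the symplectic form. It has rank $r$, and it is irreducible by (i). It contains the line bundle $\cL_i=\det\omega_i$. Hence every nonzero rational section $s$ of $\cL_i$ is a cyclic vector for $\cM_i$. The connection $\det\cM_i$ is trivial, and we choose a horizontal generator $\epsilon$. Write
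\[ W(s)=s\wedge\nabla s\wedge\dots\wedge\nabla^{r-1}s=\phi\,\epsilon. \]
Let $L_i=\partial^r+a_1\partial^{r-1}+\dots+a_r$ be the operator which annihilates $\phi^{-1/r}s$. Multiplying $s$ by a function multiplies $\phi$ by its $r$th power. Therefore $L_i$ does not depend on $s$, and $a_j\in K(X)$.

\begin{Lemma}\label{oplem}
\begin{itemize}
\item[(a)] The functions $a_j$ have degree at most $C$. The operator $L_i$ is apparent on $U$, with $b=r$ and a constant $B$. Its monodromy character is the $r$th power of the character of $\cM_i$.
\item[(b)] We have $\beta(L_i)\leq\log N$.
\end{itemize}
\end{Lemma}

\begin{proof}
The Wronskian defines a nonzero map $\cL_i^{\otimes r}\to\det\cM_i\otimes(\Omega^1_U)^{\otimes r(r-1)/2}$. Pass to a finite \'etale cover of $U$ with unipotent local monodromy. There the map extends to the canonical extensions, with logarithmic poles. The extension of $\det\cM_i$ has degree $0$, and that of $\cL_i$ has nonnegative degree by Griffiths. So the Wronskian has at most $\binom r2(2g(X)-2+|S|)$ zeros in $U$, counted with multiplicity.

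The operator $L_i$ is Fuchsian. Its singularities are among these zeros, the points of $S$, and the zeros and poles of $dt$. This bounds the degree of the $a_j$. Near a point of $U$, let $s$ generate $\cL_i$. The solutions of $L_i$ are the functions $\phi^{-1/r}\langle s,u\rangle$, where $u$ is a horizontal section of $\cM_i^\vee$. The orders of $\phi$ and of $\langle s,u\rangle$ are bounded in terms of the orders of the Wronskian and of $dt$. Since $\cM_i$ is self-dual, (a) follows.

Let $p\nmid N$. Then $\phi^{1/r}\in\overline F_0$, so over $\overline F_0$ the module defined by $L_i$ is $\cM_i$. Modulo $p$, the operator $\nabla^p$ acts on exterior powers as a derivation. By Proposition \ref{latticeprop}.(b), its $(n+1)$st power vanishes modulo $p$ on the lattice induced on $\bigwedge^nH_i$. Since $r\geq n+1$, we get $\|\nabla^{rp}\|\leq|p|$ on $\cM_i$. Hence $L_i$ is nilpotent at all places not dividing $N$, which implies (b).
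\end{proof}

To bound the height of $L_i$, we use a product formula on $K(X)$, as in \cite{Mo}. Let $\Omega$ be the set of the following absolute values, with the indicated measure:
\begin{itemize}
\item the points $x\in X(\Qbar)$ with $t(x)\neq\infty$, where $|a|_x=e^{-\ord_xa}$, with weight $h(t(x))/\deg t$;
\item the Gauss valuations $\xi$ above the finite places $v$ of $K$, with weight $w_v/\deg t$ times the local degree of $\xi$ over $K(t)$;
\item for each embedding $\iota:K\to\CC$, the points of $X_\iota(\CC)$ with $|t|=1$, with the measure $\mu_\iota/[K:\QQ]$. Here $\mu_\iota$ is the pullback of the Haar measure, normalized to mass $1$.
\end{itemize}
Then $\int_\Omega\log|a|=0$ for $a\in K(X)^\times$. Indeed, taking norms reduces this to $a=t-\alpha$ and to constants, where it follows from Jensen's formula and the usual product formula.

We give $H$ a norm at each $w\in\Omega$. At a point $x$, which lies in $U$, it is defined by the stalk. At $\xi$ it is defined by $\Lambda$, after extending scalars to $F'$. At complex points it is the Hodge norm, normalized so that the polarization identifies $H$ isometrically with its dual. Subquotients and exterior powers inherit norms. For a normed space $\mathcal E$ obtained in this way, we put $\hdeg\mathcal E=-\int_\Omega\log\|s\|$, where $s$ is a generator of $\det\mathcal E$. This degree is additive in exact sequences. Self-duality implies that $\hdeg H=0$.

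\begin{Lemma}\label{Bostlem}
We have $\hdeg\omega\geq-Cg$.
\end{Lemma}

\begin{proof}
Choose a regular projective model $\mathcal X$ of $X$ over $\cO_K$ on which both $t$ and the map to the minimal compactification of $\mathcal A_g$ are morphisms. Then $\lambda=\det\omega$ extends to a $\QQ$-line bundle on $\mathcal X$ which is nef on the fibers (\cite{FC}, V.2). We give it the Hodge metric on $|t|\leq2$, and extend this to a smooth metric. Give $\cO(1)$ on $\PP^1_\ZZ$ the metric which defines the Weil height. Computing the arithmetic intersection number with a rational section of $\lambda$, we find
\[ \overline\lambda\cdot t^*\overline{\cO(1)}=[K:\QQ]\,(\deg t)\,\hdeg\omega. \]
Computing it with the section $t$ of $\cO(1)$ instead, we find
\[ \overline\lambda\cdot t^*\overline{\cO(1)}=\hdeg\bigl(\overline\lambda\mid t^*(0)\bigr)+\sum_\iota\int_{X_\iota}\log^+|1/t|\;c_1(\overline\lambda). \]
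The integrals are nonnegative, since the Hodge metric has nonnegative curvature. The vertical components of $t^*(0)$ contribute nonnegatively, since $\lambda$ is nef on them. The horizontal part contributes $[K:\QQ]$ times the sum of the stable Faltings heights of the $\deg t$ fibers of $A$ above $t=0$, up to a normalization term $O(g)$ for each fiber. By a theorem of Bost, the stable Faltings height of an abelian variety of dimension $g$ is at least $-cg$, for an absolute constant $c$ (\cite{GR}, Appendix).
\end{proof}

The decomposition (\ref{decompeq}) need not be orthogonal at the Gauss valuations. We therefore give $H_i$ the norms of the subquotient $(H_1\oplus\dots\oplus H_i)/(H_1\oplus\dots\oplus H_{i-1})$, and give $\omega_i\subset H_i$ the induced norms. Put
\[ \eta_i=\hdeg\omega_i-\tfrac12\hdeg H_i. \]
The induced norms on $\omega_i$ are at most its norms as a subquotient of $\omega$. Hence Lemma \ref{Bostlem} gives
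\begin{equation}\label{etaeq}
\sum_i\eta_i\geq\hdeg\omega-\tfrac12\hdeg H\geq-Cg.
\end{equation}

\begin{Lemma}\label{coefflem}
There are constants $C_1,C_2>0$ such that the coefficients of $L_i$ satisfy
\[ \int_\Omega\log^+|a_j|\leq C_1\log N-C_2\eta_i. \]
\end{Lemma}

\begin{proof}
We claim that for each $w\in\Omega$ there are a number $c_w\geq1$ and a local generator $s$ of $\cL_i$ such that
\begin{equation}\label{localeq}
\|\nabla^ls\|_w\leq c_w^{\,l}\|s\|_w\quad(l\leq2r),\qquad\text{and}\qquad\int_\Omega\log c_w\leq C\log N.
\end{equation}
At a point $x$, we take a generator of the stalk. We may take $c_x=1$ if $t$ is \'etale at $x$, and $c_x=C$ at the finitely many other points. At a Gauss valuation we take $c_\xi=|N|^{-2}$, by Proposition \ref{latticeprop}.(a).

Let $z_0$ be a complex point with $|t(z_0)|=1$. We trivialize $H_i$ horizontally on the disc $|t-t(z_0)|<2$ around $z_0$. The hermitian polarization is positive on $\omega_i(z)$. So $\omega_i(z)$ is the graph of a linear map $Z(z)$ from $\omega_i(z_0)$ to its orthogonal complement, which is holomorphic in $z$ and has norm less than $1$. Let $s(z)$ be the wedge product of the vectors $e+Z(z)e$, where $e$ runs over an orthonormal basis of $\omega_i(z_0)$. Cauchy's estimates give (\ref{localeq}) with a constant $c_w\geq2$.

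The number $u_w=\|s\|_w^r/\|W(s)\|_w$ does not depend on $s$. The wedge product $\bigwedge^nH_i\times\bigwedge^nH_i\to\det H_i$ has norm at most $1$ everywhere, and it is nondegenerate on $\cM_i$. Taking its discriminant, we find $2\hdeg\cM_i\leq r\hdeg H_i$. Hence
\begin{equation}\label{ueq}
\int_\Omega\log u_w=\hdeg\cM_i-r\hdeg\cL_i\leq-r\eta_i.
\end{equation}

Put $v_w=c_w^{2r^2}u_w$. By (\ref{localeq}), we have $v_w\geq c_w$, and all ratios
\[ (\nabla^{l_1}s\wedge\dots\wedge\nabla^{l_r}s)/W(s),\qquad0\leq l_1,\dots,l_r\leq2r, \]
have absolute value at most $v_w$. By Cramer's rule, the coefficients of the monic operator $L'$ of order $r$ which annihilates $s$ are such ratios, up to sign. For $l\leq r$, the function $\partial^l\phi/\phi=\nabla^lW(s)/W(s)$ is a sum of such ratios. Since $L_i=\phi^{-1/r}L'\phi^{1/r}$, each $a_j$ is a universal polynomial over $\ZZ[1/r]$ in the ratios. As $r$ divides $N$, we conclude that $\log^+|a_j|_w\leq C\log v_w$. We integrate this, and apply (\ref{localeq}) and (\ref{ueq}).
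\end{proof}

\begin{Prop}\label{heightprop}
There is a finite-dimensional space $\Gamma\subset k(X)$, depending only on the fixed data, such that every $L_i$ is proportional to an operator in $\PP(\Gamma^{r+1})$. These operators satisfy
\[ \frac1{\mu d}\sum_ih(L_i)\leq C\log N. \]
\end{Prop}

\begin{proof}
Fix $i$. Let $a\in K[t]$ be the product of the factors $t-t(x)$, where $x$ runs over the poles of $a_1,\dots,a_r$ with $t(x)\neq\infty$, counted with multiplicity. By Lemma \ref{oplem}.(a), the coefficients of $aL_i$ lie in a fixed space $\Gamma\otimes K$, where $\Gamma$ consists of the functions with poles of bounded order above $t=\infty$ and no other poles. The height of the polynomial $a$ is at most $C+\sum h(t(x))$. This is bounded by $C+C\sum_j\int_\Omega\log^+|a_j|$.

At a finite place $v$, the norm $\|\cdot\|_v$ on $\Gamma$ is equivalent to the maximum of the Gauss valuations above $v$. The constants do not depend on $K$, and the two norms are equal for almost all $p$. At a complex embedding $\iota$, every nonzero $u\in\Gamma\otimes\CC$ satisfies $\log\|u\|\leq C+\int\log|u|\,d\mu_\iota$. This follows by compactness, since the integral is a multiple of the logarithmic Mahler measure of the norm of $u$ in $\CC[t]$, and is therefore continuous in $u$. Applying these inequalities to $u=aa_j$, we obtain
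\[ h(L_i)\leq C+C\sum_j\int_\Omega\log^+|a_j|. \]
We now sum over $i$, and use Lemma \ref{coefflem}, (\ref{etaeq}) and $g=n\mu d$.
\end{proof}

\section{Trace fields}\label{tracesec}

\begin{Thm}\label{mainthm}
There is a constant $C=C(U,n)$ such that, for every $m\geq2$, at most $m^C$ local systems in $\cV_n(U)$ satisfy $[E^\ab:\QQ]\leq m$. In particular, $[E:\QQ]\leq(2[E^\ab:\QQ])^C$ for every $V\in\cV_n(U)$.
\end{Thm}

\begin{proof}
Let $\cV$ be the set of local systems in question. It is a union of Galois orbits. Let $\varrho$ be the representation of $\Sp_{2n}$ on the $r$th tensor power of the primitive part of $\bigwedge^n\CC^{2n}$. Put $T=C_3\log m$, for a large constant $C_3$. We call $V\in\cV$ \emph{small} if the character of $\varrho(V)$ equals $\chi_L$ for some $L\in\cC\cap\Sigma(T)$.

Let $V\in\cV$, and consider its operators $L_i$. They lie in $\cC$, by Lemma \ref{oplem}.(a). Lemma \ref{inertialem}, Lemma \ref{oplem}.(b) and Proposition \ref{heightprop} show that the average of $h(L_i)+\beta(L_i)$ is at most $C\log m$. These numbers are nonnegative. If $C_3$ is large enough, at least half of the $L_i$ therefore lie in $\Sigma(T)$. Every $V_\sigma$ occurs equally often in (\ref{decompeq}), so at least half of the conjugates of $V$ are small.

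By Theorem \ref{countthm}.(a), the small local systems yield at most $m^C$ characters of $\varrho(V)$. Such a character determines the semisimple representation $\varrho(V)$. Suppose that $\varrho(V)\simeq\varrho(V')$. By (i), the matrix which conjugates one to the other normalizes $\varrho(\Sp_{2n})$. All automorphisms of this group are inner, and the kernel of $\varrho$ is contained in $\{\pm1\}$. Hence $V'$ is a twist of $V$ by one of the finitely many quadratic characters of $\pi_1(U)$.

We conclude that $\cV$ contains at most $m^C$ small local systems. They make up at least half of every Galois orbit, so $|\cV|\leq2m^C$. The last statement follows, since the orbit of $V$ has $[E:\QQ]$ elements.
\end{proof}

\begin{Rem}\label{sharprem}
The polynomial bound on the number of local systems cannot be improved, apart from the exponent. Let $U$ be $\PP^1$ minus $2n+2$ algebraic points, one of which is $\infty$. Let $\pi$ be the double cover branched at these points. Lam and Litt (\cite{LL}, \S~3) apply the middle convolution with $-1$ to $\pi_*\mathbb L$, where $\mathbb L$ is an unramified rank one local system of finite order $q>2$ on the double cover. The result is irreducible and symplectic of rank $2n$, and it occurs in a family of curves. Its monodromy group is generated by transvections, so it lies in $\cV_n(U)$. Its trace field is contained in $\QQ(\zeta_q)$, and it determines $\mathbb L$ up to inversion. Taking all $q\leq m$ gives at least a constant times $m^{2n+1}$ local systems with $[E^\ab:\QQ]\leq m$.
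\end{Rem}

In these examples $E=E^\ab$, whereas our method only bounds $[E:E^\ab]$ by a power of $[E^\ab:\QQ]$.

\begin{Question}
Is $[E:E^\ab]$ bounded in terms of $U$ and $n$, for every $n$? Does Theorem \ref{mainthm} hold for all local systems of given rank which come from geometry?
\end{Question}

\end{document}
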